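\documentclass[11pt,reqno]{amsart}
\usepackage{microtype}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\setlist[enumerate]{label={(\arabic*)}}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Stab}{Stab}
\newcommand{\sm}{\smallsetminus}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}
\title{Confined subgroups of Neretin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the confined subgroups and the uniformly recurrent subgroups of the Neretin groups.
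The relatively amenable and cocompact cases were previously settled by Caprace, Le Boudec, and Matte Bon.
\end{abstract}

\maketitle

The last few years have brought strong rigidity theorems for confined subgroups.
A closed subgroup $H$ of a locally compact group $G$ is \emph{confined} if some compact subset of $G \sm \{1\}$ meets every conjugate of $H$, or equivalently if the conjugates of $H$ do not accumulate at the trivial subgroup in the Chabauty topology.
In a simple Lie group of higher rank, every discrete confined subgroup is a lattice~\cite{FG}.
In discrete groups of homeomorphisms, confined subgroups are controlled by the commutator lemma of Le Boudec and Matte Bon~\cites{LM1,LM2}, and for topological full groups such as Thompson's group $V$ they were classified by Matte Bon~\cite{MB}.
For non-discrete groups the commutator lemma is false, as Caprace, Le Boudec, and Matte Bon point out in~\cite{CLM}.
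Those authors proved that no confined subgroup of a Neretin group is relatively amenable.
Motivated by the problem of understanding all the confined subgroups of these groups, they also classified the cocompact ones.
To our knowledge the general problem has remained open, even for discrete subgroups.
Here we solve it, and the answer has the same form as Matte Bon's in the discrete case.

Throughout, $d, k \ge 2$ and $G = \mathcal{N}_{d,k}$ is the Neretin group, acting on the boundary $X$ of its tree.
For $U \subseteq X$ open, $R(U)$ is the group of elements of $G$ that fix every point outside some compact subset of $U$.

\begin{theorem}
\label{thm}
A closed subgroup $H \le G$ is confined if and only if there is a finite set $F \subset X$ such that
\[
    R(X \sm F) \le H \le \Stab(F).
\]
\end{theorem}

In particular, no discrete subgroup of $G$ is confined.
We will see that $\Stab(F) / \overline{R(X \sm F)} \cong \Z \wr \Sym(F)$, so the list is quite explicit.

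A \emph{uniformly recurrent subgroup}~\cite{GW} is a minimal nonempty closed conjugation-invariant set of closed subgroups.
An element of $G$ fixing $\xi \in X$ shifts the levels of all small balls around $\xi$ by the same integer.
For $m \ge 0$, let $G_\xi^m$ be the group of elements fixing $\xi$ whose shift lies in $m\Z$.

\begin{corollary}
\label{cor}
\leavevmode
\begin{enumerate}
    \item The uniformly recurrent subgroups of $G$ are $\{1\}$, $\{G\}$, and the sets $\{G_\xi^m : \xi \in X\}$ for $m \ge 0$.
    \item Let $Z$ be a minimal compact $G$-space with more than one point. If no point of $Z$ has trivial stabilizer then there is a continuous equivariant map $Z \to X$.
\end{enumerate}
\end{corollary}

Our starting point is the first-moment argument with which Eberhard~\cite{E}, following \cite{DGG}, found the limiting probability that two random Sylow $2$-subgroups of $S_n$ meet trivially.
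He regards the Sylow subgroup as the automorphism group of a forest, and weighs an exponential count of its elements against the factorial sizes of conjugacy classes.
The outcome is that only products of very short cycles at the bottom of the forest can survive a random conjugation.
Automorphism groups of forests also occur as the finite quotients of the basic compact open subgroups of $G$, and we run a similar argument for a compact subset of $G$ and an arbitrary closed subgroup $H$ (Lemma~\ref{lem:moment}).
It shows that $H$ can be confined only by containing elements that move boundedly many balls.
A pigeonhole argument then shows that such elements are almost everywhere (Lemma~\ref{lem:giant}).
The strategy of looking for alternating groups in finite sections of $G$ goes back to the proofs that $G$ has no lattices~\cite{BCGM} and no nontrivial invariant random subgroups~\cite{Z}, and the comparison of two conjugates in \eqref{eq:quotient} is borrowed from~\cite{LM2}.
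The only substantial result we quote is that the Neretin groups are simple (see \cite{K} and \cite[\S 6.3]{CDM}).

\medskip

Let $X_0 = \{1, \dots, d\}^{\mathbb{N}}$ be the boundary of the rooted $d$-ary tree, let $W$ be the automorphism group of that tree, and let $X = \{1, \dots, k\} \times X_0$.
A \emph{ball} $B$ of \emph{level} $n \ge 1$ is the set of points of $X$ with prescribed first $n$ letters, and $\iota_B : X_0 \to B$ is the map that prepends these letters.
Given $\phi : X_0 \to X$ and a word $v$, put $\phi_v(x) = \phi(vx)$.
We call $\phi$ a \emph{chart} if it is injective and, for every sufficiently long word $v$, we have $\phi_v = \iota_B w$ for some ball $B$ and some $w \in W$.
The group $G$ consists of the homeomorphisms of $X$ that carry charts to charts.
It has the following transitivity property.
\begin{itemize}
    \item[$(*)$] If $\phi_1, \dots, \phi_t$ are charts with disjoint images that do not cover $X$, and so are $\psi_1, \dots, \psi_t$, then some $g \in G$ satisfies $g\phi_i = \psi_i$ for all $i$.
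\end{itemize}
Indeed, each of the two uncovered sets is a disjoint union of a positive number of balls congruent to $k - t$ modulo $d-1$, so after subdividing we can match them ball by ball.

A \emph{cell} is a coset $\phi W$, where $\phi$ is a chart.
Thus a cell is a clopen set $\phi(X_0)$ together with a tree structure, and $G$ acts on the set of cells.
When we speak of disjointness or containment we refer to the underlying sets.
A ball $B$ is always regarded as the cell $\iota_B W$.
The \emph{descendants} of $\phi W$ of \emph{depth} $j$ are the $d^j$ cells $\phi_v W$ with $|v| = j$. For large $j$ they are balls.
Conversely, any $d^j$ disjoint cells are the descendants of depth $j$ of some cell.

A \emph{family} is a finite set $\cF$ of disjoint cells, and $\cF^{(j)}$ is the family of all their descendants of depth $j$.
Let $G(\cF)$ be the group of elements of $G$ that permute the cells of $\cF$ and fix every point outside them, and let $K(\cF)$ be the kernel of its action on $\cF$. Then
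\[
    G(\cF) \cong W \wr \Sym(\cF), \qquad K(\cF) \cong W^{\cF}, \qquad G(\cF) \le G(\cF^{(j)}).
\]
Let $\cB_n$ be the family of all $N_n = k d^{n-1}$ balls of level $n$.
The groups $K_n = K(\cB_n)$ are compact and open, and they form a neighbourhood base at the identity.
It follows that each $G(\cF)$ is compact, that $K(\cF^{(j)})$ shrinks to the identity as $j \to \infty$, and that the stabilizer of a cell is open.
The group $K_1/K_n$ is the automorphism group of a forest of $k$ finite trees, so
\begin{equation}
    \label{eq:forest}
    |K_1 : K_n| = (d!)^{N_1 + \cdots + N_{n-1}} \le (d!)^{N_n}.
\end{equation}
By contrast, $G(\cB_n)$ contains a copy $\Sigma_n$ of $\Sym(\cB_n)$, of order $N_n!$, acting by substitution of prefixes.

Put $r = \max(5, d+1)$.
A family $\cF$ is \emph{good} for a closed subgroup $H \le G$ if $|\cF| \ge r$ and the group induced on $\cF$ by $H \cap G(\cF)$ contains $\Alt(\cF)$.
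If $\cF$ is good for $H$ then $g\cF$ is good for $gHg^{-1}$.

\begin{lemma}
\label{lem:lift}
Let $H \le G$ be closed and let $\cE \subseteq \cF$ be families with $|\cE| \ge r$.
If the group induced on $\cF$ by $H \cap G(\cF)$ contains $\Alt(\cE)$, then $\cE$ is good for $H$.
In particular, a subfamily of a good family is good if it has at least $r$ cells.
\end{lemma}
\begin{proof}
Let $J$ be the preimage of $\Alt(\cE)$ in $H \cap G(\cF)$.
It is compact, and restriction to the cells outside $\cE$ is a continuous homomorphism $J \to W^{\cF \sm \cE}$ whose kernel $J_0$ lies in $H \cap G(\cE)$.
The image of $J_0$ in the simple group $\Alt(\cE)$ is normal, so we only need to show that it is nontrivial.
If it were trivial, $\Alt(\cE)$ would be a continuous quotient of $J/J_0$, which is a closed subgroup of $W^{\cF \sm \cE}$.
But the level stabilizers filter $J/J_0$ with factors embedded in direct powers of $S_d$, so each of its finite simple continuous quotients has order at most $d!$, and $d! < r!/2$.
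\end{proof}

The next lemma is a variant of a classical argument of Bochert~\cite{B}.

\begin{lemma}
\label{lem:bochert}
Let $t \ge 3$, and suppose that $L \le S_M$ does not contain $\Alt(\Delta)$ for any set $\Delta$ of $t$ points.
Then $|S_M : L| \ge \lceil M/2t \rceil !$.
\end{lemma}
\begin{proof}
Join two points if some $3$-cycle in $L$ moves both.
The group $L$ contains the alternating group on each connected component, so the components have fewer than $t$ points.
Let $\Omega$ contain one point from each component.
Then $|\Omega| \ge M/t$, and $L \cap \Sym(\Omega)$ contains no $3$-cycle.

Choose $\Omega' \subseteq \Omega$ as large as possible subject to $L \cap \Sym(\Omega') = 1$.
Suppose $|\Omega'| < |\Omega|/2$.
Then some nontrivial $g \in L$ is supported in $\Omega \sm \Omega'$.
If $x$ is a point moved by $g$, then some nontrivial $h \in L$ is supported in $\Omega' \cup \{x\}$, and $h$ must move $x$.
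The supports of $g$ and $h$ meet in exactly one point, so $[g,h]$ is a $3$-cycle in $L \cap \Sym(\Omega)$, a contradiction.
Hence $|\Omega'| \ge M/2t$, and $|S_M : L| \ge |\Omega'|!$.
\end{proof}

We can now give the first-moment estimate.
Its constants depend only on $d$, $k$, and $C$.

\begin{lemma}
\label{lem:moment}
Let $C \subseteq G \sm \{1\}$ be compact.
There is some $\eta > 0$ such that the following holds for all large $n$, where $N = N_n$.
If $H \le G$ is closed, no subfamily of $\cB_n$ of size $r+1$ is good for $H$, and $\sigma \in \Sigma_n$ is uniformly random, then
\[
    \Pr\left(C \cap \sigma^{-1} H \sigma \ne \emptyset\right) \le O(1)^N N^{-\eta N}.
\]
\end{lemma}
\begin{proof}
Every $c \ne 1$ maps some ball $B'$ to a disjoint ball $B$, as cells, and the condition $cB' = B$ is open in $c$.
By compactness there is some $m$ such that for every $c \in C$ we can take $B$ and $B'$ of level at most $m$.
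Let $n \ge m$.
Since $C$ is covered by $O(1)$ cosets of $K_1$, it follows from \eqref{eq:forest} that $C$ is covered by $O(1)^N$ cosets $cK_{n+m}$ with $c \in C$.
We bound the expected number of these cosets that meet $\sigma^{-1} H \sigma$.

Fix $c \in C$ and the corresponding balls $B, B'$.
Let $\cQ_1$ be the family of balls of level $n$ in $B$, and let $M = |\cQ_1|$, so that $N/N_m \le M \le N$.
Let $S \cong S_M$ be the subgroup of $\Sigma_n$ supported in $B$.
Condition on the coset $\sigma S = \sigma_0 S$, and put $H_0 = \sigma_0^{-1} H \sigma_0$.
As $\sigma_0$ permutes $\cB_n$, the group $H_0$ satisfies the same hypothesis as $H$.
The conditional probability that $cK_{n+m}$ meets $\sigma^{-1} H \sigma$ is $|\Gamma| / M!$, where
\[
    \Gamma = \{\alpha \in S : \alpha c K_{n+m} \alpha^{-1} \cap H_0 \ne \emptyset\}.
\]
For each $\alpha \in \Gamma$ choose $u_\alpha \in K_{n+m}$ such that $h_\alpha = \alpha c u_\alpha \alpha^{-1} \in H_0$.

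Let $\cQ_2 = c^{-1} \cQ_1$, which is a partition of $B'$ into balls of level at most $n+m$.
Let $\cQ$ consist of $\cQ_1$, $\cQ_2$, and the balls of level $n$ outside $B \cup B'$.
Then $K_{n+m} \le K(\cQ)$, while $S$ and $c^{-1} S c$ are subgroups of $G(\cQ)$ supported in $B$ and $B'$ respectively.
Therefore, for $\alpha, \beta \in \Gamma$,
\begin{equation}
    \label{eq:quotient}
    h_\beta^{-1} h_\alpha
    = \beta \cdot u_\beta^{-1} \cdot (c^{-1} \beta^{-1} \alpha c) \cdot u_\alpha \cdot \alpha^{-1}
    \in H_0 \cap G(\cQ).
\end{equation}
If we identify $\cQ_2$ with $\cQ_1$ by means of $c$, this element acts as $\beta \alpha^{-1}$ on $\cQ_1$, as $\beta^{-1} \alpha$ on $\cQ_2$, and trivially on the rest of $\cQ$.
Let $L \le S \times S$ be generated by all the pairs $(\beta\alpha^{-1}, \beta^{-1}\alpha)$, and let $L_1 = \{a \in S : (a, 1) \in L\}$.
By Lemma~\ref{lem:lift} and the hypothesis on $H_0$, the group $L_1$ does not contain the alternating group on any $r+1$ cells of $\cQ_1$.
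By Lemma~\ref{lem:bochert},
\[
    |L_1| \le M! / \ell!, \qquad \text{where } \ell = \lceil M / (2r+2) \rceil.
\]

Now we count the pairs $(\alpha, \beta) \in \Gamma^2$ according to $(a, b) = (\beta\alpha^{-1}, \beta^{-1}\alpha) \in L$.
Given $b$, there are at most $|L_1|$ choices for $a$.
Given both, we have $\alpha^{-1} a^{-1} \alpha = b$ and $\beta = a\alpha$, so there are at most $M!/|\cC|$ choices for $(\alpha, \beta)$, where $\cC$ is the conjugacy class of $b$ in $S$.
There are at most $2^M$ classes, so
\[
    |\Gamma|^2 \le \sum_{\cC} |\cC| \cdot |L_1| \cdot \frac{M!}{|\cC|} \le \frac{2^M (M!)^2}{\ell!}.
\]
Put $\eta = 1/(4(r+1)N_m)$, so that $\ell \ge 2\eta N$.
Then $|\Gamma|/M! \le (2^M/\ell!)^{1/2} \le O(1)^N N^{-\eta N}$, and summing over the $O(1)^N$ cosets gives the result.
\end{proof}

Fix a closed subgroup $H$, and let ``good'' mean good for $H$.
If two good subfamilies of a family $\cF$ have a cell in common then their union is good, because the two alternating groups generate the alternating group on the union.
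Hence $\cF$ is partitioned into its maximal good subfamilies and the singletons of the cells that lie in no good subfamily.
We call the parts the \emph{components} of $\cF$.
Any element of $H$ that permutes $\cF$ also permutes its components.

\begin{lemma}
\label{lem:giant}
If $H$ is confined then there is an integer $f$ such that every family with at least $f$ cells has a good component omitting fewer than $f$ of its cells.
\end{lemma}
\begin{proof}
Let $C \subseteq G \sm \{1\}$ be a compact set meeting every conjugate of $H$.
Fix $n$ large enough that Lemma~\ref{lem:moment} applies and gives a bound less than $1$, and put $q = N_n$.
Then, for every $g \in G$, some $r+1$ cells of $\cB_n$ form a good family for $g^{-1} H g$.
In other words, $g\cB_n$ has a subfamily of size $r+1$ that is good for $H$.
Given any family of $q$ cells, by $(*)$ we can choose $g$ so that $g\cB_n$ contains $q-1$ of them.
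Discarding the extra cell if necessary and using Lemma~\ref{lem:lift}, we find that
\begin{equation}
    \label{eq:ramsey}
    \text{every family of $q$ cells has a good subfamily.}
\end{equation}
In particular every family has fewer than $q$ components, since a good subfamily lies in a single component.

Choose $j$ with $d^j \ge q + 2r$.
We claim that a family $\cF$ cannot have two distinct components $\cA, \cA'$ each with at least $q d^j$ cells.
Suppose it does.
For each $i$ with $r \le i < r+q$, form a cell $A_i$ whose descendants of depth $j$ are $i$ cells of $\cA$ and $d^j - i$ cells of $\cA'$.
There are enough cells that we need not use any of them twice, so the $A_i$ form a family.
By \eqref{eq:ramsey} this family has a good subfamily $\cE$.

Let $\cD = \cE^{(j)} \subseteq \cF$.
Both $\cD \cap \cA$ and $\cD \cap \cA'$ have at least $r$ cells, so they are good by Lemma~\ref{lem:lift}.
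No good subfamily of $\cF$ meets both, so they are the two components of $\cD$.
The group $J = H \cap G(\cE)$ permutes $\cD$, and hence permutes these two components, so $[J,J]$ preserves each of them.
But $[J,J]$ induces $\Alt(\cE)$ on $\cE$, so it is transitive on $\cE$.
This is absurd, because distinct cells of $\cE$ have different numbers of descendants in $\cD \cap \cA$.

Thus all components of $\cF$, with at most one exception, have fewer than $qd^j$ cells, and we may take $f = q^2 d^j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm}]
Suppose first that $R(X \sm F) \le H$ with $F$ finite.
Choose $|F|+1$ disjoint balls and a nontrivial element of $G$ supported in each.
For any $g \in G$ one of the balls avoids $gF$, so $gHg^{-1}$ contains one of the chosen elements.
Hence $H$ is confined.

Conversely, let $H$ be confined, and let $f$ be as in Lemma~\ref{lem:giant}.
Call a family $\cF$ \emph{stable} if $\cF^{(j)}$ is good for infinitely many $j$.
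We have
\begin{equation}
    \label{eq:stable}
    [G(\cF), G(\cF)] \le H \quad \text{for every stable family } \cF.
\end{equation}
Indeed, an element $g$ of this commutator subgroup induces an even permutation of each $\cF^{(j)}$, so $g \in H K(\cF^{(j)})$ whenever $\cF^{(j)}$ is good.
These groups $K(\cF^{(j)})$ shrink to the identity and $H$ is closed, so $g \in H$.
If $\cF$ is stable then so is $\cF^{(j)}$, and applying \eqref{eq:stable} to the latter shows that $\cF^{(j)}$ is good as soon as it has at least $r$ cells.

Call a cell $A$ stable if $\{A\}$ is stable.
The set of stable cells is invariant under $H$, and by Lemma~\ref{lem:lift} it is closed under taking descendants.
Let $F$ be the set of points of $X$ that lie in no stable cell.
Then $H \le \Stab(F)$, and every point outside $F$ lies in a stable ball.

Let $\cF$ be any family of $f$ cells.
By Lemma~\ref{lem:giant}, for each $j$ there is some $A \in \cF$ such that $\{A\}^{(j)}$ is contained in a good component of $\cF^{(j)}$.
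If $d^j \ge r$ then $\{A\}^{(j)}$ is good by Lemma~\ref{lem:lift}.
Some $A$ occurs for infinitely many $j$, so $\cF$ contains a stable cell.
If $F$ had $f$ distinct points we could surround them by disjoint balls, none of which would be stable.
Hence $|F| < f$.

Now let $Y$ be a nonempty clopen set disjoint from $F$, and let $\cF$ be a nonempty family of cells contained in $Y$.
By compactness $Y$ is covered by finitely many stable balls, so for some $i$ the family $\cF^{(i)}$ consists of stable balls.
For all large $j$, the family $\cF^{(i+j)}$ is therefore a union of good families $\{B\}^{(j)}$, where $B \in \cF^{(i)}$, each having at least $f$ cells.
The component of $\cF^{(i+j)}$ given by Lemma~\ref{lem:giant} meets all these families, so it contains them all.
Thus $\cF$ is stable.

By \eqref{eq:stable}, $H$ contains the subgroup generated by the groups $[G(\cF), G(\cF)]$, where $\cF$ runs over all families in $Y$.
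This is a nontrivial normal subgroup of $R(Y)$.
Cutting $Y$ into $k' \ge 2$ balls identifies $R(Y)$ with $\mathcal{N}_{d,k'}$, which is simple, so $R(Y) \le H$.
Finally, $R(X \sm F)$ is the union of these groups $R(Y)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Let $F \subset X$ be finite.
Recording the permutation of $F$ and the shift of levels at each point of $F$ defines a continuous homomorphism $\Stab(F) \to \Z \wr \Sym(F)$.
It is onto by $(*)$ and the transitivity of $W$ on $X_0$, and its kernel contains $R(X \sm F)$.
For all large $n$, an element of the kernel preserves, as a cell, the ball of level $n$ around each point of $F$, so it lies in $R(X \sm F) K_n$.
Hence the kernel is $\overline{R(X \sm F)}$.
In particular the closed subgroups between $R(X \sm \{\xi\})$ and $\Stab(\xi)$ are exactly the groups $G_\xi^m$.
Note also that by $(*)$, if $F \ne \emptyset$ and $\xi \in X$, there are $g_n \in G$ such that $g_n F$ lies in the ball of level $n$ around $\xi$.

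\emph{(1)}
The set $\{G_\xi^m : \xi \in X\}$ is a conjugacy class of $G$.
It is compact, because the compact group $G(\cB_1)$ is transitive on $X$, so it is a uniformly recurrent subgroup.
Conversely, let $\mathcal{H}$ be a uniformly recurrent subgroup other than $\{1\}$ and $\{G\}$, and let $H \in \mathcal{H}$.
Then $H$ is proper and confined, so the set $F$ of Theorem~\ref{thm} is nonempty.
Take $\xi$ and $g_n$ as above, and pass to a subsequence so that $g_n H g_n^{-1}$ converges to some $H' \in \mathcal{H}$.
Each element of $R(X \sm \{\xi\})$ lies in $g_n H g_n^{-1}$ for large $n$, and hence in $H'$.
Since $g_n H g_n^{-1}$ preserves $g_n F$, the limit $H'$ fixes $\xi$.
Therefore $H' = G_\xi^m$ for some $m$, and by minimality $\mathcal{H}$ is its conjugacy class.

\emph{(2)}
Write $G \sm \{1\}$ as a union of compact sets $C_1, C_2, \dots$.
The closed sets $Z_i = \{z \in Z : \Stab(z) \cap C_i \ne \emptyset\}$ cover $Z$, so by Baire's theorem some $Z_i$ has nonempty interior.
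By minimality, finitely many translates of $Z_i$ cover $Z$.
Thus a finite union of conjugates of $C_i$ meets every stabilizer, so every stabilizer is confined.
Let $F(z)$ be the finite set given by Theorem~\ref{thm} for $\Stab(z)$.
It is nonempty, since $G$ has no fixed point in $Z$.

The set $\Lambda = \{(z, \xi) \in Z \times X : R(X \sm \{\xi\}) \le \Stab(z)\}$ is closed and $G$-invariant.
It is nonempty: choose $\xi$ and $g_n$ as above for some set $F(z)$, and pair $\xi$ with a cluster point of $(g_n z)$.
By minimality $\Lambda$ projects onto $Z$.
If $(z, \xi) \in \Lambda$ then $R(X \sm \{\xi\})$ preserves $F(z)$, which forces $F(z) = \{\xi\}$.
Hence $\Lambda$ is the graph of an equivariant map $Z \to X$, and this map is continuous because its graph is closed.
\end{proof}

\begin{remark}
One may replace $W$ by the infinite iterated wreath product of any $D \le S_d$.
This gives the almost automorphism groups studied in~\cite{CDM}, and the Higman--Thompson groups when $D = 1$.
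The proof of Theorem~\ref{thm} used $D = S_d$ only in its appeal to simplicity, so the theorem holds for all these groups if $R(X \sm F)$ is replaced by the subgroup generated by the groups $[G(\cF), G(\cF)]$ with $\cF$ disjoint from $F$.
On the other hand, nothing of the kind is true for the automorphism group of a regular tree, whose cocompact lattices are confined.
There the count \eqref{eq:forest} has an analogue, but the large symmetric groups $\Sigma_n$ are missing.
\end{remark}

\end{document}
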